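# Spectral bands of pinched manifolds and Simon's quantization problem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M^n$, $n\ge3$, be a closed Riemannian manifold with $0<a\le\sec\le b$. We prove that its Laplace spectrum lies in the union of the intervals $[a\,k(k+n-1),\,b\,k(k+n-1)]$, $k\ge0$, with rigidity. This settles the higher-dimensional form of Simon's quantization conjecture. If the sectional curvature of a closed minimal $n$-submanifold of the unit sphere lies between two consecutive values $n/(s(s+n-1))$, then it is constant. There is no restriction on the dimension, the codimension or $s$.

## 1. Introduction

Manifolds are smooth and connected, and $\Delta\ge0$ is the Laplacian. Put
$$\mu_k=k(k+n-1),\qquad K(k)=n/\mu_k .$$
The coordinate functions of a minimal immersion of $M^n$ into a unit sphere satisfy $\Delta f=nf$ [Ta]. A round $n$-sphere admits such an isometric immersion exactly when its curvature is $K(s)$ for some integer $s\ge1$ [dCW].

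In 1980 U. Simon conjectured that a closed minimal *surface* with curvature between $K(s+1)$ and $K(s)$ has constant curvature. We solve the corresponding problem in dimensions $n\ge3$.

### Previous results

* **Surfaces.** The cases $s=1,2$ are in [BKSS, KS]. Ding, Ge and Li obtained partial results for $s=3$ from third-order Simons-type identities [DGL1], and later proved the conjecture for all $s$ [DGL2]. That proof uses the eigenvalue comparison on $S^2$ of Lin, Wang and Xu [LWX], together with its reverse. Both comparisons rest on Riemann–Roch.
* **$n\ge3$ and $s=1$.** Itoh [It] proved that $\sec\ge K(2)$ already forces a totally geodesic or Veronese submanifold.
* **$n\ge3$ and general $s$.** The best result I know is [DGL2], which treats *rotationally symmetric* metrics on $S^n$. In that class a lower bound on the Ricci curvature can replace the lower bound on $\sec$.
* **The spectrum for $n\ge3$.** Gaps near the bottom of the spectrum of Einstein manifolds were studied in [Si, GG]. Comparison of all eigenvalues with those of the round sphere fails under a Ricci lower bound [Ary, LWX].

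### New results

**Theorem 1.** *Let $M^n$, $n\ge3$, be a closed manifold minimally immersed in a unit sphere, and let $s\ge1$ be an integer. If*
$$\frac{n}{(s+1)(s+n)}\le\sec\le\frac{n}{s(s+n-1)},$$
*then $\sec\equiv K(s)$ or $\sec\equiv K(s+1)$. On the universal cover, the immersion is given by spherical harmonics of degree $s$ or $s+1$, respectively.*

One cannot ask in general that the immersion be the standard one, since for $n\ge3$ there are continuous families in each degree $\ge4$ [dCW].

Theorem 1 follows from an intrinsic statement.

**Theorem 2.** *Let $M^n$, $n\ge3$, be a closed Riemannian manifold with $0<a\le\sec\le b$. Then*
$$\operatorname{Spec}\Delta\subset\bigcup_{k\ge0}\,[a\mu_k,\ b\mu_k].$$
*If $M$ does not have constant curvature, every positive eigenvalue lies in one of the open intervals $(a\mu_k,b\mu_k)$.*

Round spheres attain every endpoint. The theorem locates the spectrum but does not count the eigenvalues in each band.

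We also extend the parallel mean curvature theorem of [DGL2] from surfaces to all dimensions.

**Corollary 3.** *Let $M^n$, $n\ge3$, be a closed submanifold of Euclidean space with parallel mean curvature vector $H=\frac1n\operatorname{tr}\mathrm{II}$. If $|H|^2K(s+1)\le\sec\le|H|^2K(s)$, then $\sec$ is identically equal to one of these two bounds.*

Most of the paper is the proof of the following statement.

**Proposition 4.** *Let $M^n$, $n\ge3$, be closed, let $\lambda>0$ be an eigenvalue of $\Delta$, and let $s\ge1$. If $\lambda/\mu_{s+1}\le\sec\le\lambda/\mu_s$, then $M$ has constant curvature.*

### Method

The idea of [DGL1] is to keep the components of a higher covariant derivative that are usually discarded from a Simons-type identity. They are related to curvature by commuting derivatives, and the resulting terms are balanced with free parameters. Our argument has similar features and works at every order, along the ladder of trace-free symmetric tensors. For $n=2$ this is the ladder of [LWX, DGL2].

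For $n\ge3$ there are two obstacles. First, Riemann–Roch is unavailable, and Section 3 replaces it with a sequence of elliptic equations. Second, each step of the ladder produces a "Codazzi defect" $Z$, which is absent on surfaces and enters with both signs. Section 4 absorbs all these defects using a commutation identity and explicit weights.

## 2. Two identities on the unit tangent bundle

Throughout, $n\ge3$ and
$$\ell_j=j(j+n-2),\quad d_j=2j+n-2,\quad e_j=(j+1)(j+n-2),\quad g_j=(j+1)(j+n-3).$$
For $j\ge1$ put $\sigma_j=d_j/\ell_j$ and $\rho_j=\sqrt{d_jd_{j+1}e_j}$. One checks directly that
$$\mu_j-\mu_{j-1}=e_j-e_{j-1}=d_j,\quad \ell_{j+1}-\ell_{j-1}=2d_j,\quad \ell_j\ell_{j+1}=\mu_je_j,\quad \ell_jg_j=e_{j-1}e_j. \tag{1}$$

We recall the standard calculus on the unit tangent bundle $SM$ [GK; PSU, §§1–3]. Let $N\to SM$ be the bundle with fibre $v^\perp$ at $(p,v)$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for real $L^2$ products and norms over $SM$.

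The geodesic vector field $X$ acts on functions and, by covariant differentiation, on sections of $N$. Both actions are skew-adjoint. Let $D$ and $\nabla^h$ be the vertical and horizontal gradients, which map functions to sections of $N$. Let $R$ be the symmetric endomorphism $w\mapsto R(w,v)v$ of $N$. The condition $a\le\sec\le b$ says that $a\le R\le b$.

By [PSU, Lemma 2.1], $[X,D]=-\nabla^h$ and $[X,\nabla^h]=RD$. Hence
$$X^2Du-2XDXu+DX^2u+RDu=0. \tag{2}$$

Let $\Omega_j$ be the space of smooth functions that restrict to spherical harmonics of degree $j$ on each fibre. These are the trace-free symmetric $j$-tensors on $M$. The spaces $\Omega_j$ are mutually orthogonal, and $D^*D=\ell_j$ on $\Omega_j$. One has $X=X_++X_-$, where $X_\pm:\Omega_j\to\Omega_{j\pm1}$ and $X_+^*=-X_-$. The operator $X_+$ has injective symbol. Define
$$T=\sqrt{d_jd_{j+1}/e_j}\;X_+:\Omega_j\to\Omega_{j+1},\qquad A=T^*T .$$
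Then $A$ is a nonnegative self-adjoint elliptic operator on trace-free symmetric $j$-tensors, so $A+t$ is bijective on $\Omega_j$ for every $t>0$. On $\Omega_0$ we have $T=\sqrt n\,X$ and $A=\Delta$.

The next two lemmas are known (see [GK, PSU]). We prove them because the exact constants matter.

**Lemma 5.** *There are linear operators $Z:\Omega_j\to\Gamma(N)$, with $Z=0$ on $\Omega_0$, such that:*

(a) *for $u\in\Omega_j$ and $j\ge1$,*
$$XDu=\frac{j}{j+1}DX_+u+\frac{j+n-2}{j+n-3}DX_-u-Zu;$$

(b) *$(Zu,D\varphi)=0$ for all $\varphi\in C^\infty(SM)$;*

(c) *$Z\Omega_i\perp Z\Omega_j$ for $i\ne j$;*

(d) *$ZXf=0$ for $f\in\Omega_0$.*

*Proof.* Let $j\ge1$. Regard $u$ and $u_\pm=X_\pm u$ as homogeneous harmonic polynomials in $v\in T_pM$, and let $\partial$ be the Euclidean gradient in $v$. For an orthonormal basis $E_i$ of $T_pM$, put $Y=\sum_i(\nabla_{E_i}u)E_i$. Then $\langle v,Y\rangle=u_++|v|^2u_-$. Taking the Laplacian in $v$ gives $\operatorname{div}_vY=d_ju_-$. Define
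$$Zu=Y-\frac{\partial u_+}{j+1}-\frac{(2j+n-4)\,u_-v-|v|^2\partial u_-}{j+n-3}.$$

The Cartesian components of each of the three terms are harmonic and homogeneous of degree $j$. This gives (c). Euler's identity gives $\langle Zu,v\rangle=0$ and
$$\operatorname{div}_vZu=\Big(d_j-\frac{(2j+n-4)(j+n-1)-2(j-1)}{j+n-3}\Big)u_-=0 .$$
So $Zu$ is tangent to each fibre sphere and divergence-free on it. This gives (b).

On $|v|=1$ we have $\nabla^hu=Y-(Xu)v$ and $\partial u_\pm=Du_\pm+(j\pm1)u_\pm v$. Therefore
$$\nabla^hu=\frac{Du_+}{j+1}-\frac{Du_-}{j+n-3}+Zu,$$
and (a) follows from $XD=DX-\nabla^h$.

Finally, if $u=Xf$, then $Y=(\operatorname{Hess}f)v$. Symmetry of the Hessian gives $Y=\frac12\partial u_++u_-v$, which is (d). ∎

**Lemma 6 (Pestov identity).** *For $u\in\Omega_j$ and $j\ge1$,*
$$\|T^*u\|^2=\|Tu\|^2+\sigma_j\big[(RDu,Du)-\|Zu\|^2\big]. \tag{3}$$

*Proof.* Put $m_+=\frac j{j+1}$ and $m_-=\frac{j+n-2}{j+n-3}$. Pairing (2) with $Du$ gives
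$$-\|XDu\|^2+2(DXu,XDu)-\ell_j\|Xu\|^2+(RDu,Du)=0.$$
By Lemma 5(a),(b), this is
$$\sum_\pm\big[(2m_\pm-m_\pm^2)\ell_{j\pm1}-\ell_j\big]\|X_\pm u\|^2-\|Zu\|^2+(RDu,Du)=0 .$$
The two brackets equal $\frac{j\,d_{j+1}}{j+1}$ and $-\frac{(j+n-2)d_{j-1}}{j+n-3}$. Multiplied by $\sigma_j$, they become $d_jd_{j+1}/e_j$ and $-d_{j-1}d_j/e_{j-1}$. ∎

The second identity describes how the defect $Z$ passes from one level to the next. It contains no derivative of the curvature.

**Lemma 7.** *For $w\in\Omega_j$, $u\in\Omega_{j+1}$ and $j\ge1$,*
$$g_{j+1}(ZTw,Zu)-g_j(ZT^*u,Zw)+\rho_j\big[(RDw,Zu)+(RDu,Zw)\big]=0. \tag{4}$$

*Proof.* Let $\zeta$ be in the range of $Z$. By Lemma 5(a),(b), we have $(XD\varphi,\zeta)=-(Z\varphi,\zeta)$ for all $\varphi\in\Omega_i$, $i\ge0$.

Apply (2) to $\varphi\in\Omega_i$ with $i\ge1$, and pair with $\zeta$. Expanding $X^2D\varphi=X(XD\varphi)$ by Lemma 5(a), we obtain
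$$\frac{i+2}{i+1}(ZX_+\varphi,\zeta)+\frac{i+n-4}{i+n-3}(ZX_-\varphi,\zeta)-(XZ\varphi,\zeta)+(RD\varphi,\zeta)=0 .$$
Use this with $(\varphi,\zeta)=(w,Zu)$ and with $(\varphi,\zeta)=(u,Zw)$, and add. The terms containing $XZ$ cancel because $X$ is skew-adjoint. By Lemma 5(c), what remains is
$$\frac{j+2}{j+1}(ZX_+w,Zu)+\frac{j+n-3}{j+n-2}(ZX_-u,Zw)+(RDw,Zu)+(RDu,Zw)=0 .$$
Multiply by $\rho_j=e_j\sqrt{d_jd_{j+1}/e_j}$. ∎

## 3. A ladder built from one eigenfunction

Assume the hypotheses of Proposition 4, and let $\Delta f=\lambda f$ with $f\not\equiv0$. Until the proposition is proved, we put
$$a=\lambda/\mu_{s+1},\qquad b=\lambda/\mu_s,\qquad\delta=b-a>0,$$
$$\alpha_j=\lambda-b\mu_j,\qquad\beta_j=\lambda-a\mu_j\qquad(0\le j\le s+1).$$
Thus $\alpha_0=\beta_0=\lambda$, $\ \alpha_s=\beta_{s+1}=0$, and $\beta_j-\alpha_j=\delta\mu_j$. For $0\le j\le s$ put
$$r_j=\tfrac12\big(\sqrt{\beta_j}+\sqrt{\alpha_j}\big)>0,\qquad h_j=\tfrac12\big(\sqrt{\beta_j}-\sqrt{\alpha_j}\big)\ge0,$$
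so that $4r_jh_j=\delta\mu_j$.

**Lemma 8.**

(a) *$\alpha_j/\beta_j$ is strictly decreasing for $0\le j\le s$.*

(b) *$h_j\le r_j/5$ for $0\le j\le s-1$.*

(c) *$\beta_j\le\alpha_{j-1}\le r_{j-1}^2$ for $1\le j\le s$.*

*Proof.* (a) The function $(\lambda-bt)/(\lambda-at)$ is strictly decreasing on $[0,\mu_s]$.

(b) We have $2\alpha_{s-1}-\beta_{s-1}=2(\delta d_s-a)$. This is nonnegative, because $\delta=ad_{s+1}/\mu_s$ and $d_sd_{s+1}\ge\mu_s$. By (a), $\beta_j\le2\alpha_j$ for all $j\le s-1$. Hence $h_j/r_j\le3-2\sqrt2<1/5$.

(c) The ratio $\mu_{j-1}/\mu_j=\frac{j-1}{j}\cdot\frac{j+n-2}{j+n-1}$ increases with $j$, so it is at most $\mu_s/\mu_{s+1}=a/b$. This gives the first inequality, and the second is clear. ∎

### Construction

We construct $w_j\in\Omega_j$ for $0\le j\le s$, and $x_j,y_j\in\Omega_j$ for $1\le j\le s+1$, such that $w_0=f$, $x_{s+1}=0$, and
$$u_j:=Tw_{j-1}=\sqrt{\alpha_{j-1}}\,x_j+\sqrt{\beta_{j-1}}\,y_j\qquad(1\le j\le s+1), \tag{5}$$
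$$w_j=x_j+y_j,\qquad Aw_j=\alpha_jx_j+\beta_jy_j\qquad(1\le j\le s). \tag{6}$$

Equations (6) are equivalent to
$$x_j=\frac{(\beta_j-A)w_j}{\beta_j-\alpha_j},\qquad y_j=\frac{(A-\alpha_j)w_j}{\beta_j-\alpha_j}, \tag{7}$$
which we take as the definition of $x_j,y_j$ for $j\le s$.

For $j=1$, take $w_1=Tf/\sqrt\lambda$. Then (5) holds. For $2\le j\le s$, equation (5) reads
$$\Big[2h_{j-1}A+\sqrt{\alpha_{j-1}}\,\beta_j-\sqrt{\beta_{j-1}}\,\alpha_j\Big]w_j=(\beta_j-\alpha_j)\,Tw_{j-1}.$$
Here $h_{j-1}>0$. The constant term is positive because $\alpha_j/\beta_j<\alpha_{j-1}/\beta_{j-1}\le\sqrt{\alpha_{j-1}/\beta_{j-1}}$. So there is a unique smooth solution $w_j$. Finally, put $y_{s+1}=Tw_s/\sqrt{\beta_s}$.

Define
$$S_j=\big((b-R)Dx_j,Dx_j\big)+\big((R-a)Dy_j,Dy_j\big)\ \ge0 .$$

**Lemma 9.**
$$\sum_{j=1}^{s+1}\sigma_j\big(S_j+\|Zx_j\|^2-\|Zy_j\|^2\big)\le0. \tag{8}$$

*Proof.* For $1\le j\le s+1$ let
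$$\begin{aligned}
E_j&=\|Ty_j\|^2-\beta_j\|y_j\|^2-\|Tx_j\|^2+\alpha_j\|x_j\|^2,\\
E_j'&=\|T^*y_j\|^2-\beta_{j-1}\|y_j\|^2-\|T^*x_j\|^2+\alpha_{j-1}\|x_j\|^2 .
\end{aligned}$$
We have $\alpha_{j-1}-\alpha_j=bd_j$ and $\beta_{j-1}-\beta_j=ad_j$. Also $\sigma_j\|Du\|^2=d_j\|u\|^2$ on $\Omega_j$. So (3) gives
$$E_j'-E_j=\sigma_j\big(S_j+\|Zx_j\|^2-\|Zy_j\|^2\big). \tag{9}$$

Since $TT^*w_1=\lambda w_1$, we have $E_1'=\big((TT^*-\lambda)w_1,\;y_1-x_1\big)=0$. At the top, $E_{s+1}=\|Ty_{s+1}\|^2\ge0$. It therefore suffices to show that $E_j\ge E_{j+1}'$ for $1\le j\le s$, and then to sum (9).

Write $\alpha,\beta,w$ for $\alpha_j,\beta_j,w_j$, and $u,x,y$ for $u_{j+1},x_{j+1},y_{j+1}$. By (7),
$$(\beta-\alpha)E_j=\big((A-\alpha)w,(A-\beta)w\big)=\|T^*u\|^2-(\alpha+\beta)\|u\|^2+\alpha\beta\|w\|^2 .$$
Put $\psi=\sqrt\beta\,x+\sqrt\alpha\,y$. Expanding $\|\sqrt{\alpha\beta}\,w-T^*\psi\|^2\ge0$ gives
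$$\alpha\beta\|w\|^2\ge2\sqrt{\alpha\beta}\,(u,\psi)-\|T^*\psi\|^2 .$$
Since $u=\sqrt\alpha\,x+\sqrt\beta\,y$, we also have
$$\|T^*u\|^2-\|T^*\psi\|^2=(\beta-\alpha)\big(\|T^*y\|^2-\|T^*x\|^2\big),$$
$$2\sqrt{\alpha\beta}\,(u,\psi)-(\alpha+\beta)\|u\|^2=(\beta-\alpha)\big(\alpha\|x\|^2-\beta\|y\|^2\big).$$
Together these give $(\beta-\alpha)E_j\ge(\beta-\alpha)E_{j+1}'$. ∎

## 4. Absorbing the Codazzi defects

If the $Z$-terms were absent, (8) would force every $S_j$ to vanish. We show that this conclusion still holds.

**Lemma 10.** *$S_j=0$ for $1\le j\le s+1$.*

*Proof.* Put $z_j=Zw_j$ and $\zeta_j=Zu_j$. By Lemma 5(d), $z_1=0$. For $j\le s$,
$$\|Zx_j\|^2-\|Zy_j\|^2=-\big(z_j,\,Z(y_j-x_j)\big). \tag{10}$$
For $1\le j\le s$, Lemma 7 with $w=w_j$ and $u=u_{j+1}=Tw_j$ gives
$$g_{j+1}\|\zeta_{j+1}\|^2-g_j(ZAw_j,z_j)+\rho_j\big[(RDw_j,\zeta_{j+1})+(RDu_{j+1},z_j)\big]=0. \tag{11}$$

**Step 1: the weights.** For $j\ge1$ let
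$$G_j=\frac{2}{\ell_j\ell_{j+1}}=\frac2{\mu_je_j}.$$
For $j\ge2$, the identities (1) give
$$G_{j-1}\mu_{j-1}-G_j\mu_j=\frac{2\sigma_j}{g_j},\qquad
\frac{G_{j-1}\rho_{j-1}^2}{\sigma_{j-1}g_j}=\frac{2d_j}{e_j},\qquad
\frac{G_j\rho_j^2}{\sigma_{j+1}g_j}=\frac{2d_j}{e_{j-1}}. \tag{12}$$
Put
$$P_j=G_j\rho_j\,\zeta_{j+1},\qquad Q_{j+1}=G_j\rho_j\,z_j\qquad(1\le j\le s),$$
and $P_{s+1}=Q_1=0$. By Lemma 5(c), $P_j\perp Q_j$.

Multiply (8) by $\delta$, and add $G_j$ times (11) for each $j$. This yields
$$0\ge\sum_{j=1}^{s+1}\Big[C_j+\delta\sigma_j\big(\|Zx_j\|^2-\|Zy_j\|^2\big)\Big]+\sum_{j=1}^sG_j\Big[g_{j+1}\|\zeta_{j+1}\|^2-g_j(ZAw_j,z_j)\Big], \tag{13}$$
where all terms containing $R$ are collected in
$$C_j=\delta\sigma_jS_j+\big(RD(x_j+y_j),P_j\big)+(RDu_j,Q_j).$$

**Step 2: the curvature terms.** We claim that
$$C_j\ge-\frac{3}{10\sigma_j}\|P_j\|^2-\frac{\beta_{j-1}}{4\sigma_j}\|Q_j\|^2. \tag{14}$$
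Write $r=r_{j-1}$ and $h=h_{j-1}$, and drop the index $j$ elsewhere. Put
$$W=P+rQ,\qquad U=W-hQ,\qquad V=W+hQ.$$
By (5), $C=\delta\sigma S+(RDx,U)+(RDy,V)$. By Lemma 5(b), $(Dx,U)=(Dy,V)=0$. Hence
$$C=\delta\sigma S-\big((b-R)Dx,U\big)+\big((R-a)Dy,V\big).$$
Both $b-R$ and $R-a$ are nonnegative, so completing the squares gives
$$C\ge-\frac1{4\delta\sigma}\Big[\big((b-R)U,U\big)+\big((R-a)V,V\big)\Big].$$
The bracket equals
$$\delta\|W\|^2+\delta h^2\|Q\|^2+2h\big((2R-a-b)W,Q\big).$$
Now $2R-a-b$ has operator norm at most $\delta$. Moreover
$$2\|W\|\|Q\|\le r^{-1}\|W\|^2+r\|Q\|^2,\qquad\|W\|^2=\|P\|^2+r^2\|Q\|^2.$$
So the bracket is at most
$$\delta\Big[\Big(1+\frac hr\Big)\|P\|^2+(r+h)^2\|Q\|^2\Big].$$
Here $(r+h)^2=\beta_{j-1}$. If $j\le s$, then $h/r\le1/5$ by Lemma 8(b). If $j=s+1$, then $P=0$. This proves (14).

Insert (14) into (13), use the last two identities in (12), and group the terms by level. The terms of level $1$ vanish by (10), because $z_1=0$. We obtain
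$$0\ge\sum_{j=2}^{s+1}F_j, \tag{15}$$
where
$$\begin{aligned}
F_j={}&G_{j-1}g_j\Big(1-\frac{3d_j}{5e_j}\Big)\|\zeta_j\|^2+\delta\sigma_j\big(\|Zx_j\|^2-\|Zy_j\|^2\big)\\
&-G_jg_j\Big[(ZAw_j,z_j)+\frac{\beta_jd_j}{2e_{j-1}}\|z_j\|^2\Big].
\end{aligned}$$
The second line is omitted when $j=s+1$.

**Step 3: the levels $2\le j\le s$.** Again write $r=r_{j-1}$ and $h=h_{j-1}$. Put $\eta=Z(y_j-x_j)$ and $q=rz_j$. By (5) and (6),
$$\zeta_j=q+h\eta,\qquad ZAw_j=\frac{\alpha_j+\beta_j}2\,z_j+\frac{\delta\mu_j}2\,\eta .$$
By (10), the first identity in (12), and $\delta\mu_{j-1}=4rh$, the terms of $F_j$ containing $(z_j,\eta)$ add up to
$$-\delta\Big(\sigma_j+\frac{G_jg_j\mu_j}{2}\Big)(z_j,\eta)=-2G_{j-1}g_j\,rh\,(z_j,\eta)=-2G_{j-1}g_j\,(q,\zeta_j-q).$$

By Lemma 8(c), the terms containing $\|z_j\|^2$ add up to at least
$$-G_jg_j\Big(1+\frac{d_j}{2e_{j-1}}\Big)\|q\|^2 .$$
Since $G_j/G_{j-1}=\ell_{j-1}/\ell_{j+1}$ and $\ell_{j-1}\le e_{j-1}$,
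$$\frac{G_j}{G_{j-1}}\Big(1+\frac{d_j}{2e_{j-1}}\Big)\le\frac{\ell_{j-1}+d_j/2}{\ell_{j+1}}=1-\frac{3d_j}{2\ell_{j+1}} .$$
Therefore
$$\frac{F_j}{G_{j-1}g_j}\ge\Big(1-\frac{3d_j}{5e_j}\Big)\|\zeta_j\|^2-2(q,\zeta_j)+\Big(1+\frac{3d_j}{2\ell_{j+1}}\Big)\|q\|^2. \tag{16}$$
The determinant of this quadratic form is
$$\frac{3d_j\,(5e_j-2\ell_{j+1}-3d_j)}{10\,e_j\ell_{j+1}}=\frac{3d_j\,(3\ell_j-5j-2)}{10\,e_j\ell_{j+1}} .$$
It is positive, because $\ell_j\ge3j$ when $j\ge2$ and $n\ge3$. The coefficient of $\|q\|^2$ is also positive. So the right side of (16) is positive definite in $(\zeta_j,q)$.

**Step 4: the level $j=s+1$.** Here $x_j=0$, $\ Zy_j=\zeta_j/\sqrt{\beta_s}$ and $\beta_s=\delta\mu_s$. By (1), $\sigma_j/(\mu_sG_sg_j)=d_j/(2e_j)$. Hence
$$\frac{F_{j}}{G_sg_j}=\Big(1-\frac{11\,d_j}{10\,e_j}\Big)\|\zeta_j\|^2\ge\frac4{15}\|\zeta_j\|^2,$$
since $d_j/e_j\le2/(j+1)\le2/3$.

**Conclusion.** By (15) and Steps 3 and 4, we have $z_j=0$ for $1\le j\le s$, and $\zeta_{s+1}=0$. Using (10), all the differences $\|Zx_j\|^2-\|Zy_j\|^2$ in (8) vanish. Thus $\sum_j\sigma_jS_j\le0$, and every $S_j$ is zero. ∎

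## 5. Rigidity and proofs of the main results

For a constant $\kappa$, define
$$R^\kappa(\xi,\eta)\theta=R(\xi,\eta)\theta-\kappa\big(\langle\eta,\theta\rangle\xi-\langle\xi,\theta\rangle\eta\big),\qquad \mathcal N_\kappa(p)=\{\xi\in T_pM:R^\kappa(\xi,\cdot)=0\}.$$
We use two classical facts.

* **Unique continuation [Aro].** An eigenfunction or eigenform of the Hodge Laplacian that vanishes on a nonempty open set vanishes identically.
* **Nullity foliations [Ma].** On the open set where $\dim\mathcal N_\kappa$ is minimal, $\mathcal N_\kappa$ is a smooth integrable distribution with totally geodesic leaves. These leaves are complete if $M$ is complete.

### Proof of Proposition 4

*We first show that $\operatorname{grad}f$ lies in a nullity distribution.* Write $x_1=\langle\xi_b,v\rangle$ and $y_1=\langle\xi_a,v\rangle$ with smooth vector fields $\xi_a,\xi_b$. Then
$$\xi_a+\xi_b=\sqrt{n/\lambda}\,\operatorname{grad}f .$$
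Since $S_1=0$, we have $(b-R)Dx_1=0$ and $(R-a)Dy_1=0$ pointwise. That is, $R^\kappa(\xi_\kappa,v)v=0$ for all $v$ and for $\kappa\in\{a,b\}$. The trilinear form $\langle R^\kappa(\xi_\kappa,\cdot)\cdot,\cdot\rangle$ is therefore totally skew, and the first Bianchi identity makes it zero. So $\xi_\kappa\in\mathcal N_\kappa$.

The fields $\xi_a$ and $\xi_b$ cannot both be nonzero at a point, since a plane containing both would have curvature equal to both $a$ and $b$. Hence, on the set where $df\ne0$, each of them coincides locally with either $0$ or $\sqrt{n/\lambda}\operatorname{grad}f$. This set is dense by unique continuation.

It follows that the $1$-forms dual to $\xi_a$ and $\xi_b$ satisfy $\Delta\omega=\lambda\omega$ on a dense set, and so everywhere. One of them vanishes on a nonempty open set, and so identically. Thus there is a single $\kappa\in\{a,b\}$ with $\operatorname{grad}f\in\mathcal N_\kappa$ on all of $M$.

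*We now show that $\mathcal N_\kappa=TM$.* Suppose not. On the open set $O$ of minimal nullity we then have $\mathcal N_\kappa^\perp\ne0$. For a section $\xi$ of $\mathcal N_\kappa$, define the splitting tensor on $\mathcal N_\kappa^\perp$ by
$$B_\xi E=-(\nabla_E\xi)^\perp,$$
where $\perp$ denotes projection to $\mathcal N_\kappa^\perp$. It is tensorial in $\xi$.

Choose $p\in O$ with $df(p)\ne0$, and let $\gamma$ be the unit-speed geodesic from $p$ in the direction of $\operatorname{grad}f$. It stays in a leaf in $O$ for all time, and $\mathcal N_\kappa^\perp$ is parallel along it. Since $R(E,\gamma')\gamma'=\kappa E$ for $E\perp\gamma'$, the tensor $B=B_{\gamma'}$ satisfies the usual Riccati equation
$$B'=B^2+\kappa\,\mathrm{Id}.$$
The initial value $B(0)$ is the compression of $-\operatorname{Hess}f/|df|$ to $\mathcal N_\kappa^\perp(p)$, so it is symmetric. In a suitable parallel frame, $B(t)$ is therefore diagonal, with entries solving $c'=c^2+\kappa$. As $\kappa>0$, every real solution blows up in finite time. This contradicts the smoothness of $B$ along $\gamma$.

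Hence $R^\kappa\equiv0$. ∎

### Proof of Theorem 2

If $M$ has constant curvature $\kappa\in[a,b]$, it is covered by a round sphere. Its eigenvalues are then among the numbers $\kappa\mu_k$.

Suppose the curvature is not constant, and let $\lambda>0$ be an eigenvalue. The Lichnerowicz–Obata theorem gives $\lambda>na=a\mu_1$. Choose $s\ge1$ with $a\mu_s<\lambda\le a\mu_{s+1}$. If $\lambda\ge b\mu_s$, then
$$\lambda/\mu_{s+1}\le a\le\sec\le b\le\lambda/\mu_s ,$$
which contradicts Proposition 4. So $\lambda\in(a\mu_s,b\mu_s)$. ∎

### Proof of Theorem 1

By [Ta], $n$ is an eigenvalue. Proposition 4 with $\lambda=n$ shows that $M$ has constant curvature $\kappa$. The coordinate functions lift to eigenfunctions with eigenvalue $n$ on the round sphere of curvature $\kappa$. They are therefore spherical harmonics of some degree $k$, with $\kappa=K(k)$. The pinching forces $k\in\{s,s+1\}$. ∎

### Proof of Corollary 3

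Let $F$ be the immersion. The constant $|H|$ is nonzero because $M$ is closed. The shape operator of $H$ is a Codazzi tensor with constant trace $n|H|^2$. On a closed manifold of positive sectional curvature, such a tensor is a multiple of the identity [Be, Chapter 16]. Hence $dH=-|H|^2dF$, so $F+H/|H|^2$ is constant. Thus $M$ is minimal in a sphere of radius $1/|H|$. Rescale and apply Theorem 1. ∎
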